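\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\cJ}{\mathcal J}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[A surgery formula for the CR Yamabe invariant]{Attaching Stein handles with control on the CR Yamabe constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

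\begin{document}

\begin{abstract}
We prove a surgery formula for the CR Yamabe invariant, valid for handles of every index: below a positive threshold depending only on the dimension, the invariant does not decrease along Weinstein cobordisms. In particular, it is at least equal to that threshold on every Stein fillable contact manifold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1987 Jerison and Lee \cite{JL} carried the Yamabe problem over to CR geometry. To a closed, strictly pseudoconvex CR manifold $(M^{2n+1},\xi,J)$ they attached the number $Y(M,J)$, the infimum of the total Webster scalar curvature over the contact forms of unit volume, and they showed that it never exceeds its value on the standard sphere. When positive, $Y(M,J)$ is the best constant in a subelliptic Sobolev inequality. Following what Kobayashi \cite{Kob} and Schoen \cite{Sch} had done in the Riemannian setting, Dietrich \cite{Die} then introduced the \emph{CR Yamabe invariant} of a contact manifold,
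\[
\sigma(M,\xi)=\sup_J Y(M,J),
\]
where $J$ runs over the strictly pseudoconvex CR structures on $\xi$. We refer to \cite{ST} for the dependence of $Y$ on $J$, and to \cite{LLS} for the role of invariants of this kind in Sasaki geometry.

Much of what is known about the Riemannian Yamabe invariant comes from surgery. Its positivity survives surgeries of codimension at least three, by Gromov--Lawson \cite{GL} and Schoen--Yau \cite{SY}. Quantitative statements came later. Kobayashi \cite{Kob} treated connected sums, Petean--Yun \cite{PY} the non-positive range, and finally Ammann--Dahl--Humbert \cite{ADH} proved that such surgeries do not decrease the invariant once it is truncated at a positive dimensional constant. This last formula makes the truncated invariant a bordism invariant, and gives uniform lower bounds on large classes of manifolds.

On the CR side, only the first of these quantitative steps has been taken. Dietrich \cite{Die} obtained the counterpart of Kobayashi's inequality, while Cheng--Chiu \cite{CC} and Cheng--Chiu--Ho \cite{CCH} showed that connected sums preserve the positivity of $Y$, for spherical structures and in dimension three respectively. All these works concern handles of index one. Contact topology, however, relies on Weinstein handles \cite{Wei} of every index $k\le n+1$, above all on those attached along Legendrian spheres, and to our knowledge the behaviour of $\sigma$ for $k\ge2$ has remained open. There are two reasons why the Riemannian argument does not carry over. For $n\geq 2$, integrability prevents us from patching CR structures with cutoff functions. For $n=1$, a Legendrian knot has codimension two, and in that codimension the Riemannian formula is false.

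In this paper we settle the question. We prove that there is a constant $\Lambda_n>0$ such that
\begin{equation}\label{eq:intro}
\sigma(M_+,\xi_+)\ \ge\ \min\{\sigma(M_-,\xi_-),\Lambda_n\}
\end{equation}
for every Weinstein cobordism from $(M_-^{2n+1},\xi_-)$ to $(M_+^{2n+1},\xi_+)$. There is no restriction on $n\ge 1$, on the indices of the handles, or on the sign of the invariant. Our main result, Theorem \ref{thm:main}, is more precise: it computes the exact limit of the Yamabe constants of a family of hypersurfaces realizing the surgery, and expresses the threshold in terms of explicit hypersurfaces of $\C^{n+1}$. Its simplest consequence is Corollary \ref{cor:stein}, by which all Stein fillable contact manifolds of a given dimension satisfy the CR Sobolev inequality with one and the same constant, for suitable fillable CR structures.

Let us comment on the method. As in Eliashberg's construction of Stein handles \cite{Eli} (see also \cite{FK,CE}), we keep an ambient complex structure fixed and only move a hypersurface, so integrability is automatic. Those constructions control the Levi form, whereas the Webster curvature involves four derivatives of a defining function, and so we need a different shape. From \cite{ADH} we borrow the idea of a long neck that drifts slowly through a family of model spaces. Our models are the hypersurfaces
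\[
\im w-(1-\tau)|w|=2|\im z|^2+|\zeta|^2,\qquad (z,\zeta,w)\in\C^{k-1}\times\C^{n+1-k}\times\C^*,\quad 0<\tau\le 1,
\]
which join the Heisenberg group to a round tube about a totally real plane. For $k=n+1$ they are the familiar tubes about real hyperbolic space inside the ball, cf.\ \cite{Lem}. The key fact is that their CR Yamabe operators have a spectral gap that is uniform in $\tau$. Thanks to it we never have to solve, or to blow up, the Yamabe equation: a localization argument in the spirit of Lions \cite{Lio} and a cutoff on a long neck, as in \cite{Kob}, are enough.

Section \ref{sec:control} contains the analytic preliminaries. The models are studied in Section \ref{sec:models} and transplanted to a general handle in Section \ref{sec:handle}, with the help of a radius function described in Appendix \ref{app:radius}. The main theorem is stated and proved in Section \ref{sec:main}. In Section \ref{sec:appl} we derive \eqref{eq:intro}, the uniform bound mentioned above, a lower bound in terms of the singularities of a Stein filling, and a cobordism invariance property.

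\section{Controlled pseudohermitian manifolds}\label{sec:control}

Fix $n\ge1$ and set $p=2+2/n$. Our CR manifolds are smooth, integrable, strictly pseudoconvex, of dimension $2n+1$ and without boundary. They need not be compact or connected. Contact structures are cooriented, and contact forms have positive Levi form. Given such a form $\theta$ on $N$, we write $R$ for the Webster scalar curvature, $\nabla_b$ for the horizontal gradient, $\Delta_b\le 0$ for the sub-Laplacian, and $B(q,r)$ for Carnot--Carath\'eodory balls. Integrals are taken with respect to $\theta\wedge d\theta^n$. With the normalizations of \cite{JL}, we put
\[
L=-p\Delta_b+R,\qquad E(v)=\int_N p|\nabla_bv|^2+Rv^2,\qquad Y(N)=\inf_{0\neq v\in C_c^\infty(N)}\frac{E(v)}{\|v\|_p^2}.
\]
Both $E(v)$ and $\|v\|_p$ are unchanged if $(\theta,v)$ is replaced by $(u^{2/n}\theta,v/u)$ with $u>0$, and the curvature of $u^{2/n}\theta$ is $u^{1-p}Lu$. Integration by parts gives
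\begin{equation}\label{eq:ground}
E(v)=\int_N pu^2|\nabla_b(v/u)|^2+\frac{Lu}{u}\,v^2 .
\end{equation}
Moreover, if $\chi_1,\chi_2$ are Lipschitz functions with $\chi_1^2+\chi_2^2=1$, then
\begin{equation}\label{eq:IMS}
\begin{split}
E(v)&=E(\chi_1v)+E(\chi_2v)-p\int_N\bigl(|\nabla_b\chi_1|^2+|\nabla_b\chi_2|^2\bigr)v^2,\\
\|v\|_p^2&\le\|\chi_1v\|_p^2+\|\chi_2v\|_p^2,
\end{split}
\end{equation}
the second line being the triangle inequality in $L^{p/2}$.

We let $d^c=\frac i2(\bar\partial-\partial)$, and regard $\ddb\rho=(\rho_{j\bar l})$ as a Hermitian form. The curvature of a hypersurface will be computed by the following formula of Li and Luk \cite{LL}.

\begin{lemma}\label{lem:LL}
Let $\{\rho=0\}\subset\C^{n+1}$ be strictly pseudoconvex, and set
$\cJ(\rho)=-\det\left(\begin{smallmatrix}\rho&\rho_{\bar l}\\ \rho_j&\rho_{j\bar l}\end{smallmatrix}\right)$.
The Webster Ricci tensor of $\theta=d^c\rho$ is the restriction to the complex tangent spaces of
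\[
(n+1)\frac{\det(\rho_{j\bar l})}{\cJ(\rho)}\,\ddb\rho-\ddb\log\cJ(\rho),
\]
and $R$ is its trace with respect to $\ddb\rho$.
\end{lemma}

We shall work with triples $(N,\theta,u)$, where $u$ is a smooth positive function on $N$.

\begin{definition}\label{def:control}
Given $K>1$, we say that $(N,\theta,u)$ is \emph{$K$-controlled} at $q\in N$ if:
\begin{enumerate}[(1)]
\item a neighborhood of the closed unit ball $\overline B$ of the Heisenberg group admits a contact embedding into $N$, sending $0$ to $q$, such that on $\overline B$ the Levi metric of $\theta$ lies strictly between $K^{-1}$ and $K$ times the standard one;
\item $|R|<K$ and $Lu>u/K$ at $q$.
\end{enumerate}
\end{definition}

In (1) the two contact forms, hence the two volume forms, are automatically comparable. By Darboux's theorem, if $Lu(q)>0$ then the triple is $K$-controlled at $q$ for some $K$.

\begin{lemma}\label{lem:sobolev}
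Let $(N,\theta,u)$ be $K$-controlled at every point of an open set $N_0$. There is $C=C(n,K)$ such that all $v\in C_c^\infty(N_0)$ satisfy
\[
\int_N|\nabla_bv|^2+v^2\le CE(v),\qquad
\|v\|_p^p\le CE(v)\sup_{q\in N_0}\|v\|_{L^p(B(q,1))}^{p-2}.
\]
In particular, $Y(N_0)\ge1/C$.
\end{lemma}

\begin{proof}
By \eqref{eq:ground} we have $\int v^2\le KE(v)$, and hence $p\int|\nabla_bv|^2\le(1+K^2)E(v)$. This is the first inequality.

Let $r=K^{-1/2}/10$. For $q\in N_0$ the ball $B(q,10r)$ lies in the chart of Definition \ref{def:control}, so the volumes of $B(q,r/2)$ and $B(q,5r)$ are bounded above and below in terms of $n$ and $K$. Therefore, if $\{q_j\}$ is a maximal $r$-separated subset of the support of $v$, the balls $B(q_j,2r)$ have overlap at most $C(n,K)$. Let $\eta_j$ be $1/r$-Lipschitz cutoff functions, equal to $1$ on $B(q_j,r)$ and to $0$ outside $B(q_j,2r)$. The Sobolev inequality of the Heisenberg group \cite{FS}, applied in each chart, yields
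\[
\sum_j\|\eta_jv\|_p^2\le C\sum_j\int_N|\nabla_b(\eta_jv)|^2\le CE(v).
\]
We conclude because $\|v\|_p^p\le\sum_j\|\eta_jv\|_p^p\le\sup_j\|\eta_jv\|_p^{p-2}\sum_j\|\eta_jv\|_p^2$.
\end{proof}

We say that pointed triples $(N_i,\theta_i,u_i,q_i)$ \emph{converge} to $(N,\theta,u,q)$ if every relatively compact open neighborhood of $q$ admits, for large $i$, contact embeddings into $N_i$ sending $q$ to $q_i$, along which the contact forms, the CR structures and the functions $u_i/u_i(q_i)$ converge smoothly to their counterparts on $N$.

This holds in the following situation. In suitable holomorphic coordinates $N_i=\{\rho_i=0\}$ and $\theta_i=d^c\rho_i$; the functions $\rho_i$ converge in $C^\infty_{loc}$ to a defining function $\rho$ of $N$, with $\theta=d^c\rho$; and the base points and the normalized functions $u_i$ converge as well. Indeed, over compact sets $N_i$ is then a small graph over $N$. Moser's proof of Gray's theorem corrects the graph map to a contact embedding, and a small contact isotopy adjusts the base point.

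\begin{remark}\label{rem:conv}
We shall use three consequences of convergence.
\begin{enumerate}[(a)]
\item If the limit is $K$-controlled at $q$, then $N_i$ is $K$-controlled at $q_i$ for large $i$, because the inequalities in Definition \ref{def:control} are strict.
\item Transplanting test functions gives $\limsup Y(N_i)\le Y(N)$.
\item If $N$ is complete and $Y(N)>0$, then $\liminf Y(B(q_i,T))\ge Y(N)$ for each $T>0$. Indeed, $B(q_i,T)$ eventually lies in the image of $B(q,2T)$, where H\"older's inequality gives $E_i(v)\ge(1-o(1))E(v)-o(1)\|v\|_p^2$.
\end{enumerate}
\end{remark}

\section{A family of model hypersurfaces}\label{sec:models}

Fix $1\le k\le n+1$. On $\C^{n+1}=\C^{k-1}\times\C^{n+1-k}\times\C$ we use the coordinates $z=x+iy$, $\zeta$ and $w=s+it$. Where $w\ne0$, we define
\begin{equation}\label{eq:model}
h=2|y|^2+|\zeta|^2,\qquad \varphi=h-t,\qquad \ell=\log|w|,\qquad G=1+\frac{\varphi}{|w|}=\frac{h+|w|-t}{|w|}.
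\end{equation}
The function $G$ is non-negative, and vanishes exactly on the totally real half-space $D_\infty=\{y=0,\ \zeta=0,\ s=0,\ t>0\}$. Our models are
\[
Z_\tau=\{G=\tau\},\qquad\theta_\tau=d^c(G/\tau),\qquad 0<\tau\le1 .
\]
With $\lambda=1-\tau$ we have $|w|(G-\tau)=h+\lambda|w|-t$. This function has negative $t$-derivative, and is strictly plurisubharmonic if $\lambda>0$. For $\lambda=0$ it equals $|z|^2+|\zeta|^2-\re(z\cdot z-iw)$. Hence every $Z_\tau$ is smooth and strictly pseudoconvex, and $(Z_1,|w|\theta_1)$ is an open subset of the Heisenberg group with its flat contact form.

The translations in $x$ and the dilations $(z,\zeta,w)\mapsto(\mu z,\mu\zeta,\mu^2w)$, $\mu>0$, preserve $G$. They bring any point of $\{G\le1\}$ into the compact set
\[
Q=\{G\le1,\ x=0,\ |w|=1\}.
\]
In particular the models are complete. We add to the family the tube
\[
Z_0=\{(z,\zeta)\in\C^k\times\C^{n+1-k}:\ g_0=1\},\qquad g_0=|\im z|^2+|\zeta|^2,\qquad\theta_0=d^cg_0 ,
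\]
on which the real translations act cocompactly. It arises through the following elementary blow-up.

\begin{lemma}\label{lem:tube}
Let $g_i\ge0$ converge smoothly to $g$ near $o\in\C^{n+1}$. Suppose that $g_i$ vanishes on a $k$-dimensional submanifold $D_i$, that $D_i$ converges smoothly to $D\ni o$, and that the quadratic Taylor polynomial of $g$ at $o$ is $g_0$ in suitable complex linear coordinates. Let $q_i\to o$ satisfy $g_i(q_i)=\gamma_i^2$ with $\gamma_i>0$, and let $o_i\in D_i$ be closest to $q_i$. Then:
\begin{enumerate}[(1)]
\item $(q_i-o_i)/\gamma_i$ is bounded, and $\gamma_i^{-2}g_i(o_i+\gamma_i\,\cdot\,)\to g_0$ in $C^\infty_{loc}(\C^{n+1})$;
\item every limit of $dg_i(q_i)/|dg_i(q_i)|$ vanishes on $T_oD$.
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel of $g_0$ has dimension $k$, so it equals $T_oD$. Thus $g_i\ge c\dist(\cdot,D_i)^2$ near $o$, for some $c>0$ and all large $i$. Since $g_i$ and $dg_i$ vanish at $o_i$, (1) follows from Taylor's formula. Then (2) holds because along $Z_0$ the form $dg_0$ is non-zero and vanishes on that kernel.
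\end{proof}

The only point of $Q\cap D_\infty$ is $(0,0,i)$. There $G$ has quadratic Taylor polynomial $2|y|^2+s^2/2+|\zeta|^2$, which is equivalent to $g_0$. So, if $\tau_i\to0$, any sequence of pointed models $Z_{\tau_i}$ subconverges to $Z_0$, and every point of $Z_0$ occurs as a limit of base points.

\begin{lemma}\label{lem:curv}
For $0\le\tau\le1$ the Webster scalar curvature of $(Z_\tau,\theta_\tau)$ satisfies
\[
R\ge n^2\,\frac{1-\tau}{2-\tau}.
\]
\end{lemma}

\begin{proof}
By continuity we may assume $0<\tau<1$. Put $\Phi=(t-2|y|^2)/|w|$, so that $G=1-\Phi+|\zeta|^2/|w|$ and $\lambda\le\Phi\le1$ on $Z_\tau$. The complex Hessian of $\rho=h+\lambda|w|-t$ is diagonal, with entries $1,\dots,1,\lambda/(4|w|)$. Therefore, on all of $\{w\neq0\}$,
\begin{align*}
\cJ(\rho)&=|\rho_w|^2+\frac{\lambda}{4|w|}\bigl(4|y|^2+|\zeta|^2-\rho\bigr)\\
&=\frac14\Bigl(1-\frac{2\lambda t}{|w|}+\lambda^2\Bigr)+\frac{\lambda}{4|w|}\bigl(2|y|^2+t-\lambda|w|\bigr)=\frac{1-\lambda\Phi}{4}.
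\end{align*}
Locally $|w|$ is the squared modulus of a holomorphic function, so
\[
\cJ(G-\tau)=|w|^{-n-2}\cJ(\rho)=\tfrac14|w|^{-n-2}\bigl(1-(1-\tau)\Phi\bigr).
\]
Differentiating this identity in $\tau$ gives $\det(G_{j\bar l})=\frac14|w|^{-n-2}\Phi$. Since $\log|w|$ is pluriharmonic and $|\zeta|^2/|w|$ is plurisubharmonic, we also have
\[
\ddb\log\cJ(G-\tau)=\ddb\log(1-\lambda\Phi)\le\frac{-\lambda\,\ddb\Phi}{1-\lambda\Phi}\le\frac{\lambda\,\ddb G}{1-\lambda\Phi}.
\]
By Lemma \ref{lem:LL}, the scalar curvature of $d^cG$ on $Z_\tau$ is at least
\[
n\,\frac{(n+1)\Phi-\lambda}{1-\lambda\Phi}\ge\frac{n^2\lambda}{1-\lambda^2}.
\]
Dividing the contact form by $\tau=1-\lambda$ multiplies the curvature by $\tau$, which gives the claim.
\end{proof}

The bound degenerates at $\tau=1$. To obtain a uniform spectral gap we therefore need a non-constant supersolution.

\begin{proposition}\label{prop:models}
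There are positive constants $a,\beta,K$, depending only on $n$ and $k$, with the following property. Set
\begin{equation}\label{eq:f}
f=\ell-\beta\,\frac{h}{|w|},
\end{equation}
and let $u=e^{af}$ on $Z_\tau$ for $\tau>0$, and $u=1$ on $Z_0$. Then each $(Z_\tau,\theta_\tau,u)$, $0\le\tau\le1$, is $K$-controlled at every point.
\end{proposition}

\begin{proof}
Translations and dilations change $f$ by a constant, so for $\tau>0$ it is enough to consider points of $Q$.

We first work on $Z_1$. As $|w|\theta_1$ is flat, $L(e^{n\ell/2})=0$. Hence
\[
\Delta_b\ell=-\tfrac n2|\nabla_b\ell|^2\qquad\text{on }\{R=0\}.
\]
Since $w$ is a CR function, $\nabla_b\ell$ vanishes only where the complex tangent space is $\ker dw$, that is, where $h=0$. At such a point $h/|w|$ attains its minimum $0$, with non-zero horizontal Hessian, so $\Delta_b(h/|w|)>0$. By compactness we can fix $\beta>0$ so small that $\Delta_bf<0$ on $Z_1\cap\{R=0\}$.

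Next, on every $Z_\tau$ with $\tau>0$,
\[
Lu/u=R-pa\,\Delta_bf-pa^2|\nabla_bf|^2 .
\]
In the blow-up of Lemma \ref{lem:tube} the function $f$ becomes constant, so $|\nabla_bf|$ and $\Delta_bf$ tend to zero uniformly as $\tau\to0$. By Lemma \ref{lem:curv} there is thus $\tau_0>0$ such that $Lu>0$ whenever $\tau\le\tau_0$ and $0<a\le1$. On the compact set $Q\cap\{G\ge\tau_0\}$ we have $R\ge0$. The zeros of $R$ lie on $Z_1$, and at those zeros $\Delta_bf<0$. Hence $Lu>0$ on this set too, if $a$ is small enough.

Each model is now controlled at each point, for some constant. Every sequence of pointed models subconverges to a pointed model, so Remark \ref{rem:conv}(a) shows that a single constant $K$ suffices.
\end{proof}

We can now define the thresholds:
\begin{equation}\label{eq:Lambda}
\Lambda_{n,k}=\inf_{0<\tau\le1}Y(Z_\tau),\qquad
\Lambda_n=\min\{Y(S^{2n+1}),\Lambda_{n,1},\dots,\Lambda_{n,n+1}\}.
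\end{equation}
They are \emph{positive} by Proposition \ref{prop:models} and Lemma \ref{lem:sobolev}. By Remark \ref{rem:conv}(b) we also have $Y(Z_0)\ge\Lambda_{n,k}$.

\section{Shaping the handle}\label{sec:handle}

In this section and in the next one we work in the following setting:
\begin{equation}\tag{$\star$}\label{eq:setting}
\parbox{0.85\textwidth}{$X$ is a complex manifold of dimension $n+1$, and $\varphi:X\to\R$ is smooth and strictly plurisubharmonic. The set $\{0\le\varphi\le1\}$ is compact and contains exactly one critical point $P$. This point is non-degenerate, has index $k\ge1$, and $0<\varphi(P)<1$.}
\end{equation}
We put $M=\{\varphi=0\}$, $M_+=\{\varphi=1\}$ and $\Omega=\{\varphi<0\}$. Shrinking $X$, we may assume that $\varphi:X\to(-2c,1+c)$ is proper for some $c>0$, and has no other critical point.

We use the K\"ahler metric $\ddb\varphi$. The gradient flow of $\varphi$ expands the form $d^c\varphi$ exponentially. As is well known \cite{CE}, it follows that $d^c\varphi$ vanishes on the tangent spaces of the stable manifold $D$ of $P$. Hence $k\le n+1$, and there is an orthogonal splitting
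\[
TX|_D=TD\oplus J\,TD\oplus F
\]
with $F$ a complex subbundle. The disc $D$ crosses $M$ orthogonally along the attaching sphere $S$, which is isotropic. Our first task is to find functions near $D$ that play the roles of $h$ and $w$ in \eqref{eq:model}.

\begin{lemma}\label{lem:hw}
On a tubular neighborhood $U$ of $D$, define $h(\exp(Jy+\zeta))=2|y|^2+|\zeta|^2$ for $y\in TD$ and $\zeta\in F$. There is a smooth function $w=s+it:U\to\C$ such that:
\begin{enumerate}[(1)]
\item $\varphi=h-t$;
\item $s=0$ and $ds=2d^c\varphi$ at the points of $D$; in particular $ds$ vanishes on $TD\oplus F$;
\item $\bar\partial w=O(\dist(\cdot,D)^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $t=h-\varphi$ and $\alpha=-2d^ct$. At the points of $D$ we have $dh=0$ and $\ddb h=\ddb\varphi$, so there $\alpha=2d^c\varphi$ and $d\alpha=0$. In particular $\alpha$ pulls back to zero on $D$. Let $s$ be the integral of $\alpha$ along the normal geodesics issuing from $D$. The homotopy formula for the radial retraction onto $D$ gives $ds-\alpha=O(\dist(\cdot,D)^2)$. This proves (3), since $\bar\partial w$ is the $(0,1)$-part of $ds-\alpha$. It also proves (2), because $\nabla\varphi$ is tangent to $D$, so that $d^c\varphi$ vanishes on $F$.
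\end{proof}

We take $U$ so thin that $w$ is bounded and the sets $\{h\le r,\ t\le r\}$ are compact for small $r$. On $U\cap\{w\ne0\}$ we define $\ell$, $G$ and $f$ by the formulae \eqref{eq:model} and \eqref{eq:f}. Again $G\ge0$, with equality exactly on $D\cap\{t>0\}$, and $G<1$ if and only if $\varphi<0$. On $\overline\Omega\cap U$ we have $0\le h\le t\le|w|$ and $|\varphi|\le|w|$. Hence, where $|w|$ is small,
\begin{equation}\label{eq:dist}
\dist(\cdot,S)\le C|w|^{1/2}\qquad\text{on }\overline\Omega\cap U .
\end{equation}

\begin{lemma}\label{lem:parabolic}
Let $q_i\in\overline\Omega\cap U$ satisfy $0<r_i=|w(q_i)|\to0$. Then there are holomorphic coordinate systems, with ranges exhausting $\C^{n+1}$, in which $q_i$ stays bounded and the functions $w/r_i$, $h/r_i$ converge in $C^\infty_{loc}$ to the functions $w$, $h$ of Section \ref{sec:models}. Moreover $D\cap\{t>0\}$ converges smoothly to $D_\infty$.
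\end{lemma}

\begin{proof}
Let $o\in S$. By Lemma \ref{lem:hw} the $2$-jet of $w$ at $o$ is holomorphic, and $\ker dw(o)$ is the complex tangent space $T_oS\oplus JT_oS\oplus F_o$ of $M$. So we can choose holomorphic coordinates $(x+iy,\zeta,\omega)$ centered at $o$, with bounds that are uniform in $o$, such that
\[
w=\omega+O_3,\qquad h=2|y|^2+|\zeta|^2+c_o(\re\omega)^2+O_3,\qquad T_oD=\{y=0,\ \zeta=0,\ \re\omega=0\}.
\]
Here $c_o$ is a constant, and $O_m$ denotes a smooth function vanishing to order $m$ at $o$. The disc $D$ is a graph over $(x,\im\omega)$ with $(y,\zeta)=O_2$. Since $s=0$ on $D$, we also have $\re\omega=O_3$ there.

Now take $o$ closest to $q_i$, divide $x+iy$ and $\zeta$ by $r_i^{1/2}$, and divide $\omega$ by $r_i$. The convergence statements follow from the expansions above. The points $q_i$ stay bounded by \eqref{eq:dist} and because $\omega(q_i)=w(q_i)+O(r_i^{3/2})$.
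\end{proof}

We now build the new hypersurface. It depends on a small $\e>0$ and on a number $\delta=\delta(\e)\in(0,\e]$ to be chosen. Let $\gamma:\R\to[\delta,1]$ be the radius function of Lemma \ref{lem:radius}, so that
\begin{equation}\label{eq:gamma}
\gamma=\delta\ \text{ on }(-\infty,-3/\e],\qquad\gamma=1\ \text{ on }[-2/\e,\infty),\qquad\gamma^{m-1}|\gamma^{(m)}|\le C_m\e^m\quad(m\ge1).
\end{equation}
Set $r=e^{-3/\e}/4$. Let $\chi=\chi(t)\in[0,1]$ be a smooth function that vanishes for $t\le r/4$ and equals $1$ for $t\ge r/2$, and put
\[
\widetilde G=\chi G+(1-\chi)h .
\]
This function is smooth on $U$, does not depend on $\delta$, and is bounded below by a positive multiple of $h$. It vanishes on $D$. At each point of $D$ its quadratic Taylor polynomial is a positive multiple of that of $h$, plus a non-negative multiple of $ds^2$. By Lemma \ref{lem:hw}(2), this polynomial is equivalent to $g_0$.

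Let $\Omega_\e$ be the union of the three open sets
\[
\Omega\setminus\{q\in U:|w|\le e^{-2/\e}\},\qquad
\{|w|>r,\ G<\gamma(\ell)^2\},\qquad
\{t<3r,\ \widetilde G<\delta^2\},
\]
the last two being taken in $U$, and let $M_\e=\partial\Omega_\e$.

These sets fit together when $\delta$ is small. The second one lies in $\{t>0\}$, and agrees with $\Omega$ where $|w|\ge e^{-2/\e}$. Where $r<|w|\le4r$ it is given by $G<\delta^2$, which forces $t>(1-\delta^2)|w|>r/2$ and hence $G=\widetilde G$. The third one lies in $\{|s|<r/4\}$, so its closure misses $\{t\ge0,\ |w|\ge4r\}$. Thus $M_\e$ is compact, and is the union of an unchanged part of $M$ and of
\[
\text{the \emph{neck} }\{|w|>r,\ G=\gamma(\ell)^2\}\qquad\text{and the \emph{tube} }\{t<3r,\ \widetilde G=\delta^2\}.
\]
Note that $D\cup\{\varphi\le-c\}\subset\Omega_\e$. Near the neck and near the tube we set, respectively,
\[
\rho_\e=\frac{G}{\gamma(\ell)^2}-1,\quad u=e^{af},\qquad\text{and}\qquad\rho_\e=\frac{\widetilde G}{\delta^2}-1,\quad u=e^{a\chi f}.
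\]
The two definitions agree on the overlap. Finally, let $\theta_\e=d^c\rho_\e$. For $b>0$ we denote by $N_\e(b)$ the union of the tube and of the part of the neck where $|w|<b$.

\begin{proposition}\label{prop:handle}
One can choose $\delta(\e)$, and a number $b_*>0$ independent of $\e$, so that for all small $\e$ the following statements hold.
\begin{enumerate}[(1)]
\item $M_\e$ is a smooth, strictly pseudoconvex boundary, and its outward conormal is nowhere a negative multiple of $d\varphi$.
\item $(M_\e,\theta_\e,u)$ is $K$-controlled at every point of $N_\e(b_*)$, with $K$ as in Proposition \ref{prop:models}.
\item If $\e_i\to0$, $b_i\to0$ and $q_i\in N_{\e_i}(b_i)$, then $(M_{\e_i},\theta_{\e_i},u,q_i)$ subconverges to a pointed model $Z_\tau$, $0\le\tau\le1$. Along any sequence $\e_i\to0$, every $Z_\tau$ with $\tau>0$ arises in this way.
\end{enumerate}
\end{proposition}

\begin{proof}
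We first treat the points $q$ of the tube with $t\le2r$, keeping $\e$ fixed. As $\delta\to0$ they accumulate on a compact part of $D$. Lemma \ref{lem:tube} applies with $g_i=\widetilde G$, and $u$ is a fixed smooth function. Thus, if $\delta$ is small enough, each such $q$ has holomorphic coordinates in which $|q|\le2$ and both $\rho_\e-(g_0-1)$ and $\log(u/u(q))$ have $C^m$ norm less than $\e$ on the ball of radius $m=\lfloor1/\e\rfloor$.

We claim that, for $\delta$ small, $d\rho_\e(q)$ is not a negative multiple of $d\varphi(q)$. Away from $P$ this follows from Lemma \ref{lem:tube}(2), since $d\varphi$ does not vanish on $TD$ there. Near $P$ we have $t<0$, so $\widetilde G=h$. Let $V$ be the radial vector field of the tubular neighborhood. The normal derivatives of $\varphi$ vanish along $D$, and its Hessian at $P$ is positive definite on $(T_PD)^\perp$. Hence $Vh$ and $V\varphi$ are both positive at the points near $P$ that are not on $D$, which proves the claim. We fix $\delta(\e)\le\e$ with all these properties.

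The remaining points of the tube belong to the neck, and all points of the neck not yet treated have $|w|>2r$. So let $\e_i\to0$, and let $q_i$ be a point of the neck of $M_{\e_i}$ with $2r<|w(q_i)|\to0$. Use the coordinates of Lemma \ref{lem:parabolic}. Passing to a subsequence, $q_i$ converges to a point with $|w|=1$, and $\gamma_i=\gamma(\ell(q_i))$ converges to $\sqrt\tau$ for some $\tau\in[0,1]$. On $\{w\ne0\}$ the functions $G$, $\varphi/|w(q_i)|$, $\ell-\ell(q_i)$ and $f-\ell(q_i)$ converge smoothly to their model versions. We distinguish two cases.

\smallskip
\emph{Case $\tau>0$.} By \eqref{eq:gamma}, $\gamma(\ell)\to\sqrt\tau$ in $C^\infty_{loc}(\{w\ne0\})$. Since $\delta(\e_i)\to0$, it follows in particular that $|w(q_i)|/r\to\infty$. So $\rho_{\e_i}\to G/\tau-1$, and the limit is $Z_\tau$. Along $Z_\tau$ both $\partial_tG$ and $\partial_t\varphi$ are negative. Hence, for large $i$, $d\rho_{\e_i}(q_i)$ is not a negative multiple of $d\varphi(q_i)$.

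\smallskip
\emph{Case $\tau=0$.} Now $q_i$ tends to a point of $D_\infty$. We rescale once more, by $\gamma_i$, and apply Lemma \ref{lem:tube} to $G$. By \eqref{eq:gamma}, the functions $\nu\mapsto\gamma(\ell(q_i)+\gamma_i\nu)/\gamma_i$ tend to $1$ in $C^\infty_{loc}(\R)$. Therefore $\rho_{\e_i}\to g_0-1$ and $u/u(q_i)\to1$, so the limit is $Z_0$. By Lemma \ref{lem:tube}(2), the limiting directions of $d\rho_{\e_i}(q_i)$ vanish on $TD_\infty$. That of $d\varphi(q_i)$ is $-dt$, which does not. So the two covectors are not proportional for large $i$.

\smallskip
This proves the first assertion in (3). For the second one, choose $\ell_i\in[-3/\e_i,-2/\e_i]$ with $\gamma(\ell_i)^2=\tau$, and apply Lemma \ref{lem:parabolic} at points of $D$ where $t=e^{\ell_i}$. As in the first case, $\rho_{\e_i}\to G/\tau-1$.

If no $b_*$ made (1) and (2) true on $N_\e(b_*)$ for all small $\e$, we would find a sequence as in (3) along which one of them fails. This contradicts the above analysis, Proposition \ref{prop:models} and Remark \ref{rem:conv}(a). Near the points of $M_\e$ outside $N_\e(b_*)$ the domain $\Omega_\e$ coincides with $\Omega$, and there (1) is clear.
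\end{proof}

\section{The main theorem and its proof}\label{sec:main}

We are ready to combine the results of the previous sections.

\begin{theorem}\label{thm:main}
Let $n\ge1$, let $(X,\varphi)$ be as in \eqref{eq:setting}, and let $\Lambda_{n,k}>0$ be defined by \eqref{eq:Lambda}. For small $\e>0$ there are closed, strictly pseudoconvex hypersurfaces $M_\e\subset X$ such that:
\begin{enumerate}[(1)]
\item $M_\e$ coincides with $M=\{\varphi=0\}$ outside a neighborhood of the disc $D\cap\{\varphi\ge0\}$, and this neighborhood shrinks to the disc as $\e\to0$;
\item $M_\e$ is contactomorphic to $M_+=\{\varphi=1\}$;
\item $\displaystyle\lim_{\e\to0}Y(M_\e)=\min\{Y(M),\Lambda_{n,k}\}$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:fill}
No assumption is made on the sign of $Y(M)$, or on the CR structure near the attaching sphere. Also, $\Omega_\e$ and $\Omega$ differ by a relatively compact subset of $X$. So if $X$ is open in a complex manifold where $M$ bounds a compact strictly pseudoconvex domain, then $M_\e$ bounds such a domain as well.
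\end{remark}

\begin{proof}
We take the hypersurfaces of Proposition \ref{prop:handle}, for which (1) holds by construction. Write $\Lambda=\Lambda_{n,k}$.

\medskip
\textbf{Step 1:} \emph{$M_\e$ is contactomorphic to $M_+$.}

Let $\rho$ be a defining function of $\Omega_\e$ that is strictly plurisubharmonic near $M_\e$, and let $\Sigma=\{\varphi=-c\}\cup(D\cap\{\varphi\ge-c\})$. By Proposition \ref{prop:handle}(1) there is a thin collar $\{|\rho|\le\eta\}$ of $M_\e$, disjoint from $\Sigma$, on which $d\rho$ is neither zero nor a negative multiple of $d\varphi$. Let $\kappa$ be a smooth convex function that vanishes on $(-\infty,-\eta/2]$ and has positive derivative on $(-\eta/2,\infty)$. For $A>0$ set
\[
\varphi_A=\varphi+A\kappa(\rho)
\]
on the collar, and $\varphi_A=\varphi$ on the rest of $\Omega_\e$. This function is strictly plurisubharmonic, equals $\varphi$ near $\Sigma$, and has $P$ as its only critical point. As $A\to\infty$ the level set $\{\varphi_A=A\kappa(0)\}$ converges smoothly to $M_\e$. By Gray's theorem it is contactomorphic to $M_\e$ for large $A$.

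Now compare the two cobordisms $\{-c\le\varphi\le1\}$ and $\{-c\le\varphi_A\le A\kappa(0)\}$, with the forms $d^c\varphi$ and $d^c\varphi_A$. In each of them the K\"ahler gradient of the function lies in the kernel of the form, and its flow preserves that kernel. Near $\Sigma$ the two forms and the two gradients coincide. By Morse theory, $\Sigma$ has arbitrarily small neighborhoods whose frontier $H$ is smooth and is crossed transversally outwards by the gradient. In either cobordism, every trajectory not contained in $D$ meets both $H$ and the top boundary exactly once. Hence both top boundaries are contactomorphic to $(H,\ker d^c\varphi)$, which proves (2).

\medskip
\textbf{Step 2:} \emph{the sets $N'_\e=N_\e(e^{-1/\e})$ satisfy $\liminf_{\e\to0}Y(N'_\e)\ge\Lambda$.}

From now on, $C$ denotes constants independent of $\e$. By Proposition \ref{prop:handle}(2), Lemma \ref{lem:sobolev} applies on $N_\e(b_*)\supset N'_\e$. In particular $Y(N'_\e)>0$.

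Suppose that $m_i=Y(N'_{\e_i})\to m<\Lambda$ for some sequence $\e_i\to0$. Choose $v_i\in C_c^\infty(N'_{\e_i})$ with $\|v_i\|_p=1$ and $E(v_i)\to m$. By Lemma \ref{lem:sobolev} we have $\int v_i^2\le C$, and there are $c_0>0$ and $q_i\in N'_{\e_i}$ such that $\|v_i\|^2_{L^p(B(q_i,1))}\ge c_0$. By Proposition \ref{prop:handle}(3) we may assume that the manifolds pointed at $q_i$ converge to a model.

Given $T>1$, choose $C/T$-Lipschitz functions with $\chi_1^2+\chi_2^2=1$, such that $\chi_1=1$ on $B(q_i,T)$ and $\chi_1$ is supported in $B(q_i,2T)$. Put $\mu_i=\|\chi_1v_i\|_p^2\in[c_0,1]$. By \eqref{eq:IMS} and Remark \ref{rem:conv}(c),
\[
E(v_i)\ge(\Lambda-o(1))\,\mu_i+m_i(1-\mu_i)-CT^{-2}.
\]
Letting $i\to\infty$ we get $(\Lambda-m)c_0\le CT^{-2}$, which is false for large $T$.

\medskip
\textbf{Step 3:} \emph{$\liminf_{\e\to0}Y(M_\e)\ge\min\{Y(M),\Lambda\}$.}

We endow $M_\e$ with a contact form equal to $\theta_\e$ on $N_\e(b_*)$. Consider the collar
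\[
A_\e=\{q\in M\cap U:\ -2/\e<\ell<-1/\e\}\subset M\cap M_\e,
\]
on which $\theta_\e=|w|^{-1}d^c\varphi$. The differential $dw$ vanishes on the contact planes of $M$ along $S$. So \eqref{eq:dist} gives
\begin{equation}\label{eq:gradw}
|\nabla_bw|^2\le C|w|\qquad\text{near $S$ in }(M,d^c\varphi),
\end{equation}
and consequently $|\nabla_b\ell|\le C$ on $(A_\e,\theta_\e)$. Using functions of $\e\ell$, we thus find smooth $\chi_1,\chi_2$ on $M_\e$ with $\chi_1^2+\chi_2^2=1$, whose gradients are supported in $A_\e$ and bounded by $C\e$. We arrange that $\chi_2$ is supported in $N'_\e$, and $\chi_1$ in the unchanged part $M\setminus\{|w|\le e^{-2/\e}\}$.

Let $v\in C^\infty(M_\e)$ satisfy $\|v\|_p=1$, and set $v_j=\chi_jv$. By \eqref{eq:IMS},
\begin{equation}\label{eq:split}
E(v)\ge E(v_1)+E(v_2)-C\e^2\int_{A_\e}\bigl(v_1^2+v_2^2\bigr).
\end{equation}
Lemma \ref{lem:sobolev} gives $\int v_2^2\le CE(v_2)$. To estimate $v_1$, fix a cutoff function $\psi$ on $M$, independent of $\e$, which equals $1$ near $S$ and is supported in $\{|w|<b_*\}$. Then $\psi v_1$ is supported in $N_\e(b_*)$, so that
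\[
\int_{A_\e}v_1^2\le CE(\psi v_1)\le C\bigl(E(v_1)+C\bigr).
\]
For the last inequality we use conformal invariance to compute both energies on the fixed closed manifold $(M,d^c\varphi)$. There it follows from H\"older's inequality and $\|v_1\|_p\le1$.

We insert these bounds in \eqref{eq:split} and use Step 2. Since $\|v_j\|_p\le1$, we obtain, uniformly in $v$,
\[
E(v)\ge(1-C\e^2)\bigl(E(v_1)+E(v_2)\bigr)-C\e^2\ge Y(M)\|v_1\|_p^2+\Lambda\|v_2\|_p^2-o(1).
\]
If $Y(M)\le0$, the right-hand side is at least $Y(M)-o(1)$. If $Y(M)>0$, it is at least $\min\{Y(M),\Lambda\}-o(1)$, by the second line of \eqref{eq:IMS}.

\medskip
\textbf{Step 4:} \emph{$\limsup_{\e\to0}Y(M_\e)\le\min\{Y(M),\Lambda\}$.}

The bound by $\Lambda$ follows from Proposition \ref{prop:handle}(3) and Remark \ref{rem:conv}(b).

For the other bound, note that $S$ has codimension at least two in $M$, and that $s|_M$ vanishes on $S$ with non-zero differential. By \eqref{eq:dist}, the set $M\cap\{|w|\le2b\}$ thus has volume $O(b^{3/2})$ with respect to $d^c\varphi$. By \eqref{eq:gradw}, a cutoff function of $|w|/b$ that vanishes for $|w|\le b$ and equals $1$ for $|w|\ge2b$ has horizontal Dirichlet integral $O(b^{1/2})$. Hence $Y(M)$ can be computed with test functions that vanish near $S$. Each of these is a test function on $M_\e$ for small $\e$, which completes the proof.
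\end{proof}

\begin{remark}
We have not computed the numbers $\Lambda_{n,k}$, and we do not claim that no other construction gives a larger threshold. For $k=1$, compare the inequality of \cite{Die}, in which no threshold appears.
\end{remark}

\section{Consequences for the CR Yamabe invariant}\label{sec:appl}

Call a closed CR manifold \emph{fillable} if it bounds a relatively compact, strictly pseudoconvex domain in a complex manifold. Let $\sigma^{f}(M,\xi)\le\sigma(M,\xi)$ be the supremum of $Y$ over the fillable CR structures on $\xi$. We agree that $\sup\emptyset=-\infty$, and that the empty manifold has $Y=+\infty$. For $n\ge2$ every closed CR manifold is fillable, by \cite{Ohs,Ros} and resolution of singularities, so that $\sigma^f=\sigma$. For $n=1$ fillability is a real restriction.

We rely on the following realization theorem of Eliashberg and Cieliebak--Eliashberg, see \cite{Eli} and \cite[Section 13.2]{CE}. \emph{If a Weinstein cobordism is Stein near its negative boundary then, after a target reparametrization of its Morse function, this Stein structure extends to the whole cobordism, with that function as plurisubharmonic function. The resulting Weinstein structure is homotopic to the given one.} In particular, the contact structure on the positive boundary only changes by an isotopy.

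\begin{corollary}\label{cor:formula}
Let $n\ge1$. If there is a Weinstein cobordism from $(M_-^{2n+1},\xi_-)$ to $(M_+^{2n+1},\xi_+)$, then
\[
\sigma(M_+,\xi_+)\ge\min\{\sigma(M_-,\xi_-),\Lambda_n\},
\]
and the same holds for $\sigma^f$. In particular, $\sigma(M_+,\xi_+)\ge\sigma(M_-,\xi_-)$ whenever $\sigma(M_-,\xi_-)\le0$.
\end{corollary}

\begin{proof}
Perturbing the Morse function and cutting along regular levels, we reduce to the case of one critical point. If its index is zero, then $M_+$ is the disjoint union of $M_-$ and a standard sphere, and $Y(M_-\sqcup S^{2n+1})=\min\{Y(M_-),Y(S^{2n+1})\}$.

Otherwise, let $J$ be a CR structure on $\xi_-$ induced by an embedding as a hypersurface in a complex manifold. A thin outer collar of this hypersurface is a Stein cobordism without critical points. Attach to it a piece of the symplectization, followed by the given cobordism with its Liouville form multiplied by a large constant. The realization theorem then places us in the setting \eqref{eq:setting}, with $M=(M_-,J)$. Theorem \ref{thm:main} gives
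\[
\sigma(M_+,\xi_+)\ge\min\{Y(M_-,J),\Lambda_n\}.
\]
By Remark \ref{rem:fill} the new structures are fillable if $J$ is. This proves the statement for $\sigma^f$, and for $\sigma$ when $n\ge2$.

When $n=1$ there is no integrability condition. So, up to an isotopy given by Gray's theorem, any CR structure is a smooth limit of real-analytic ones, and $Y$ is continuous under such limits. Real-analytic structures embed as hypersurfaces by \cite{AF}, and the statement for $\sigma$ follows.
\end{proof}

Taking $M_-=\emptyset$, we obtain the uniform bound announced in the introduction.

\begin{corollary}\label{cor:stein}
Every Stein fillable contact manifold $(M^{2n+1},\xi)$ satisfies
\[
\Lambda_n\le\sigma^f(M,\xi)\le\sigma(M,\xi)\le Y(S^{2n+1}).
\]
For $n=1$ this holds whenever $\xi$ carries a fillable CR structure.
\end{corollary}

\begin{proof}
The lower bound is Corollary \ref{cor:formula}, and the upper bound is due to Jerison--Lee \cite{JL}. In dimension three, the contact structure of a fillable CR manifold is Stein fillable by Bogomolov--de Oliveira \cite{BdO}.
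\end{proof}

The same constant thus serves for all unit cotangent bundles and all links of isolated hypersurface singularities of dimension $2n+1$. The uniformity has some content even where positivity is obvious. If a finite group $\Gamma\subset U(2)$ acts freely on $S^3$, constant test functions show that the round quotient has $Y\le|\Gamma|^{-1/2}Y(S^3)$, whereas $\sigma^f(S^3/\Gamma)\ge\Lambda_1$. For large $\Gamma$ the round structure is therefore far from maximal, even among fillable structures.

In higher dimensions, a value of $\sigma$ below the threshold can always be traced back to singularities. By \cite{Ohs,Ros}, a closed connected CR manifold of dimension at least five bounds a relatively compact domain, with finitely many singular points, in a normal Stein space. The link of each singular point carries a canonical contact structure \cite{Var}.

\begin{corollary}
Let $(M^{2n+1},\xi,J)$ be a closed connected CR manifold with $n\ge2$. Let $(M_0,\xi_0)$ be the disjoint union of the links of the singular points of its normal Stein filling. Then $\sigma(M,\xi)\ge\min\{\sigma(M_0,\xi_0),\Lambda_n\}$.
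\end{corollary}

\begin{proof}
By Cartan's theorems there is a holomorphic map $\Psi$, from a neighborhood of the closed filling to some $\C^m$, which is a local embedding everywhere and vanishes exactly at the singular points. The function $\varphi=|\Psi|^2$ is strictly plurisubharmonic on the regular part, and its small positive levels are copies of $(M_0,\xi_0)$. Add $A\kappa(\rho)$ to it near $M$, as in Step 1 of the proof of Theorem \ref{thm:main}, so that one regular level becomes smoothly close to $M$. After a small perturbation to a Morse function we obtain a Stein cobordism from $(M_0,\xi_0)$ to $(M,\xi)$, and Corollary \ref{cor:formula} applies.
\end{proof}

We end with a topological consequence, parallel to the bordism invariance found in \cite{ADH}. For a closed almost contact manifold $M^{2n+1}$ let
\[
\overline\sigma(M)=\min\Bigl\{\Lambda_n,\ \sup_\xi\sigma(M,\xi)\Bigr\},
\]
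where $\xi$ runs over the contact structures in the given almost contact class.

\begin{corollary}
Let $n\ge2$, and let $W^{2n+2}$ be a compact, connected, almost complex cobordism from $M_-$ to $M_+$. If the pair $(W,M_+)$ is $n$-connected, then $\overline\sigma(M_+)\ge\overline\sigma(M_-)$. If $(W,M_-)$ is $n$-connected as well, then $\overline\sigma(M_+)=\overline\sigma(M_-)$ provided that the reversed cobordism also carries an almost complex structure inducing the given almost contact classes.
\end{corollary}

\begin{proof}
Since $n\le\dim W-4$, a theorem of Wall \cite{Wal} shows that $W$ is built on $M_+$ with handles of index at least $n+1$. Dually, it is built on $M_-$ with handles of index at most $n+1$. By Eliashberg's existence theorem \cite[Section 13.1]{CE}, every contact structure on $M_-$ in the given class is then the negative boundary of a Weinstein structure on $W$, in the homotopy class of the given almost complex structure. Corollary \ref{cor:formula} gives the inequality. The equality follows by exchanging the roles of the two ends.
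\end{proof}

The existence of such cobordisms has been reduced to bordism theory by Bowden--Crowley--Stipsicz \cite{BCS}.

\appendix

\section{Choosing the radius function}\label{app:radius}

In Section \ref{sec:handle} the radius $\delta$ of the tube is chosen after the length of the neck. This is possible because the bounds below do not depend on $\delta$.

\begin{lemma}\label{lem:radius}
There are constants $C_m$ such that, for all $\e>0$ and $\delta\in(0,1/4]$, some smooth function $\gamma:\R\to[\delta,1]$ satisfies \eqref{eq:gamma}.
\end{lemma}

\begin{proof}
Fix smooth non-decreasing functions $\kappa_1,\kappa_2:\R\to\R$ such that
\[
\kappa_1(x)=\begin{cases}1,&x\le0,\\ x,&x\ge2,\end{cases}\qquad
\kappa_2(x)=\begin{cases}x,&x\le1/2,\\ 1,&x\ge1,\end{cases}
\]
and set $\gamma(\ell)=\kappa_2\bigl(\delta\,\kappa_1((\e\ell+3)/\delta)\bigr)$. Then $\gamma=\delta$ for $\ell\le-3/\e$, and $\gamma=1$ for $\ell\ge-2/\e$. Where $\e\ell+3\le2\delta$ we have $\gamma=\delta\kappa_1((\e\ell+3)/\delta)\le2\delta$ and $|\gamma^{(m)}|\le\e^m\delta^{1-m}\sup|\kappa_1^{(m)}|$. Elsewhere $\gamma=\kappa_2(\e\ell+3)\le1$ and $|\gamma^{(m)}|\le\e^m\sup|\kappa_2^{(m)}|$. In both cases $\gamma^{m-1}|\gamma^{(m)}|\le C_m\e^m$.
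\end{proof}

\end{document}
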